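# Adaptive Quantum Security from Parallel Security

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantum version of the composition theorem "two weak make one strong" (Maurer and Pietrzak, TCC 2004). If two independent random oracles $U_1,U_2$ each look ideal under one round of parallel queries, then $U_2^{-1}U_1$ looks ideal to adaptive adversaries, with a loss that does not depend on the dimension. This gives an adversary rule for quantum relational Hoare logic with expectations, and it makes every additive-error unitary design adaptively secure at twice the cost. As an application, we show that the five-round Feistel network with modular addition is a strong quantum pseudorandom permutation.

## 1 Introduction

A coupling proof compares two programs by correlating their random choices. Relational Hoare logics turn such proofs into formal derivations. In the quantum setting, qRHL [Unr19] shows that two programs behave identically, and its variants with expectations [LU21, BHY+20] show that they behave almost identically. Their main intended use is cryptography. A judgment, however, concerns two fixed programs. A security proof must also handle an adversary who chooses each input after seeing the previous outputs.

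Classically, there is a general way to cross this gap. If two independent random permutations $F,G$ are secure against non-adaptive queries, then $G^{-1}\circ F$ is secure against adaptive queries in both directions [MP04, MPR07]. One can therefore find a coupling for fixed inputs and let the composition theorem deal with the adversary. This is how coupling proofs for block ciphers proceed [MRS09, HR10].

We know of no quantum counterpart of this theorem. The classical proofs show that the composed system is *exactly* ideal unless an unlikely event occurs, and this statement is false for quantum queries (Appendix A). Accordingly, adaptivity has been a separate obstacle for each construction. Pseudorandom unitaries were obtained for parallel queries [MPSY24] before they were obtained for adaptive ones [MH25]. For the Feistel network [LR88], security against quantum queries in both directions was shown only recently, with seven rounds [Car25].

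In this work, we prove the quantum composition theorem. It holds for every compact group of oracles, so it covers random functions, permutations and unitaries at once. We draw three consequences.

- The logic of [LU21] gets an adversary rule whose premises contain no adversary.
- Two samples from a unitary $q$-design with additive error $\varepsilon$ withstand $q$ adaptive queries with error $4q\sqrt\varepsilon$.
- Five Feistel rounds over $\mathbb Z_N$ withstand $q$ quantum queries in both directions with error $O(q^3/\sqrt N)$. Over $\mathbb Z_2^n$ we get the same bound for seven rounds.

**Related work.** Complete quantum relational logics for fixed programs are given in [BGWZ25, BGK+26]. For designs, the generic route from additive error to adaptive security passes through relative error and loses a factor $d^{2q}$ in dimension $d$ [BHH16].

For Feistel networks over $\mathbb Z_2^n$, three rounds are broken by forward quantum queries [KM10], and four rounds by queries in both directions [IHM+19]. A security proof for four rounds and forward queries [HI19] turned out to have a gap, and was recovered for non-adaptive queries [BCEJ24]. The best positive result for both directions that we know is Carolan's seven-round theorem [Car25]. Modular addition was proposed as a defence against Simon-type attacks in [AR17].

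Our proofs purify the oracle, as in [Zha19], and use a hybrid argument in the style of [BBBV97]. The Feistel analysis uses Zhandry's Fourier databases and compares them with the path-recording state of [MH25]. The new idea in the composition theorem is that the purification of either factor makes the adversary look parallel to the other factor.

**Organization.** Sections 2 and 3 fix notation and define oracles and adversaries. Section 4 describes the composition theorem and the resulting rule, and Section 5 proves them. Section 6 analyzes Feistel networks. Appendix A compares our theorem with the classical one.

## 2 Preliminaries: States, Representations, and Judgments

**States and distances.** We write $\mathsf{proj}(\psi):=\psi\psi^*$. The *Bures distance* $\mathsf B(\rho,\sigma)$ of two positive trace-class operators is the least distance $\|\Psi-\Phi\|$ between purifications of $\rho$ and $\sigma$. We use the following standard facts (see [Wat18, Ch. 3]).

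- $\mathsf B$ is a metric, and channels do not increase it.
- For normalized states, $\frac12\|\rho-\sigma\|_1\le\mathsf B(\rho,\sigma)\le\sqrt{\|\rho-\sigma\|_1}$.
- (Uhlmann's theorem.) Let $\Psi\in\mathcal A\otimes\mathcal V$ and $\Phi\in\mathcal B\otimes\mathcal V$ purify $\rho$ and $\sigma$ on $\mathcal V$, with $\mathcal A$ finite dimensional and $\dim\mathcal B\ge\dim\mathcal A$. Then some isometry $V:\mathcal A\to\mathcal B$ satisfies $\|V\Psi-\Phi\|=\mathsf B(\rho,\sigma)$.

We omit identity factors, as in $V\Psi$.

**Representations.** Throughout, $\mathcal G$ is a compact group, possibly finite, and $\mathsf h$ is its Haar probability measure. The letters $\pi,\omega$ denote continuous finite-dimensional unitary representations, and $\bar\omega$ is the complex conjugate of $\omega$.

Let $\mathsf{Coef}(\omega)$ be the span of the functions $g\mapsto\langle v,\omega(g)w\rangle$. This is a finite-dimensional, translation-invariant subspace of $L^2(\mathsf h)$. By Schur orthogonality, an irreducible representation occurs in $\omega$ iff its matrix coefficients lie in $\mathsf{Coef}(\omega)$.

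**Judgments.** We need the logic of [LU21] only for terminating programs with finite-dimensional memories. There, $\{\mathsf A\}\,\mathfrak c\sim\mathfrak d\,\{\mathsf C\}$ means the following. For all unit vectors $\psi_1,\psi_2$, there is a separable state $\rho$ with marginals $[\![\mathfrak c]\!](\mathsf{proj}(\psi_1))$ and $[\![\mathfrak d]\!](\mathsf{proj}(\psi_2))$ such that
$$\operatorname{tr}\mathsf A\,\mathsf{proj}(\psi_1\otimes\psi_2)\le\operatorname{tr}\mathsf C\rho .$$
Quantum equality of the two memories is the expectation $\mathsf{EQUAL}:=\frac12(\mathsf{id}+\mathsf{SWAP})$.

## 3 Oracles and adversaries

**Adaptive adversaries.** Fix a representation $\pi$. An *oracle* is an element $g\in\mathcal G$, sampled once from a distribution $\mu$. A *forward query* applies $\pi(g)$ to a designated register, and an *inverse query* applies $\pi(g)^{-1}$. To allow controlled queries, replace $\pi$ by its direct sum with the trivial representation.

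An *adversary* makes $q$ queries in a fixed sequence of directions. Between queries, it applies arbitrary channels to a workspace $\mathcal W$ that contains the query register. We write $\rho_\mu$ for its final state, averaged over $g\sim\mu$. Its *advantage* is $\frac12\|\rho_\mu-\rho_{\mathsf h}\|_1$.

The *type* of the adversary is $\omega:=\pi_1\otimes\dots\otimes\pi_q$, where $\pi_t:=\pi$ if the $t$-th query is forward and $\pi_t:=\bar\pi$ otherwise. Thus $\omega=\pi^{\otimes q}$ if all queries are forward. The same holds for arbitrary directions if $\pi$ is real.

**Parallel adversaries.** A parallel adversary submits all its queries at once, possibly entangled with each other and with a reference system. It sees the channel
$$\Phi^\omega_\mu(\rho):=\int\omega(g)\rho\,\omega(g)^*\,d\mu(g).$$

**Definition 1 (Parallel distance).** We set
$$\beta_\omega(\mu):=\sup_\varphi\ \mathsf B\bigl(\Phi^\omega_\mu(\mathsf{proj}(\varphi)),\ \Phi^\omega_{\mathsf h}(\mathsf{proj}(\varphi))\bigr),$$
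where $\varphi$ ranges over unit vectors in the space of $\omega$ tensored with any reference space.

Three properties follow directly from the definition.

- **(P1)** $\beta_\omega(\mu)\le\|\Phi^\omega_\mu-\Phi^\omega_{\mathsf h}\|_\diamond^{1/2}$.
- **(P2)** $\beta_{\bar\omega}=\beta_\omega\le\beta_{\omega\otimes\omega'}$. (Conjugate the input; add dummy queries and discard their answers.)
- **(P3)** If every irreducible constituent of $\omega$ occurs in $\omega'$, then $\beta_\omega\le\beta_{\omega'}$. (Then $\omega$ embeds isometrically into a multiple of $\omega'$.)

## 4 Description of the results

### 4.1 The composition theorem

**Theorem 1 (Two weak make one strong).** *Let $g_1\sim\mu_1$ and $g_2\sim\mu_2$ be independent, and let $\nu$ be the distribution of $g_2^{-1}g_1$. Every adversary with $q$ queries and type $\omega$ satisfies*
$$\tfrac12\|\rho_\nu-\rho_{\mathsf h}\|_1\ \le\ \mathsf B(\rho_\nu,\rho_{\mathsf h})\ \le\ 2q\,\bigl(\beta_\omega(\mu_1)+\beta_\omega(\mu_2)\bigr).$$

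**Functions and permutations.** For the group of functions from a finite set to a finite abelian group, $g_2^{-1}g_1$ is the pointwise difference. For a symmetric group, we take the in-place oracle $\pi(g)|x\rangle:=|g(x)\rangle$. This representation is real, so security against parallel *forward* queries gives security against adaptive queries in *both* directions.

**Unitaries.** With (P1), we obtain the following.

**Corollary 1.** *Let $\mu$ be a distribution on $\mathrm U(d)$ whose $q$-fold twirl is within diamond distance $\varepsilon$ of the Haar twirl. For independent $U_1,U_2\sim\mu$, every adversary making $q$ adaptive forward queries to $U_2^{-1}U_1$ has advantage at most $4q\sqrt\varepsilon$.*

For example, the PFC ensemble has $\varepsilon=O(q/\sqrt d)$ [MPSY24]. The corollary therefore gives a short proof that adaptively secure pseudorandom unitaries exist if quantum-secure one-way functions do. This was first shown in [MH25].

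### 4.2 The adversary rule

Let $\mathfrak{par}(\mu)$ be a program with denotation $\Phi^\omega_\mu\otimes\mathsf{id}$, where the untouched variables have the same dimension as $\omega$. Let $\mathfrak{adv}(\mu)$ be the program that samples $g\sim\mu$, runs a given adversary with $q$ queries and type $\omega$, and discards $g$.

**Theorem 2.** *The following rule is sound, with $\nu$ as in Theorem 1:*
$$\frac{\{(1-\varepsilon_i)\,\mathsf{EQUAL}\}\ \mathfrak{par}(\mu_i)\sim\mathfrak{par}(\mathsf h)\ \{\mathsf{EQUAL}\}\ \text{ for }i=1,2\qquad \varepsilon:=8q(\sqrt{\varepsilon_1}+\sqrt{\varepsilon_2})\le1}{\{(1-\varepsilon)\,\mathsf{EQUAL}\}\ \mathfrak{adv}(\nu)\sim\mathfrak{adv}(\mathsf h)\ \{\mathsf{EQUAL}\}}$$

The premises compare two fixed programs. By Lemma 2(b) below, they hold with $\varepsilon_i=2\beta_\omega(\mu_i)$ whenever this number is at most $1$. So the rule applies to every pair of oracles with sufficiently small parallel distance.

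## 5 Soundness

### 5.1 Proof of the composition theorem

For a distribution $\mu$, let $\mathcal E_\mu:=L^2(\mu)\oplus\ell^2(\mathbb N)$. Let $J_\mu$ send a continuous function on $\mathcal G$ to its class in $L^2(\mu)\subseteq\mathcal E_\mu$. As a map on $\mathsf{Coef}(\omega)\subseteq L^2(\mathsf h)$, it may be far from an isometry. The next lemma shows that it is close to one on covariant vectors.

**Lemma 1.** *Let $\theta$ be a unitary representation of $\mathcal G$ on a Hilbert space $\mathcal V$. Let $F(g):=\theta(g)F_0$ for a unit vector $F_0$, and assume $F\in\mathsf{Coef}(\omega)\otimes\mathcal V$. Then there is an isometry $V:\mathsf{Coef}(\omega)\to\mathcal E_\mu$ with*
$$\|VF-J_\mu F\|\le\beta_\omega(\mu).$$

*Proof.* The vectors $F(g)$ span a finite-dimensional $\theta$-invariant space $\mathcal V_0$. The matrix coefficients of $\theta$ on $\mathcal V_0$ are spanned by the functions $g\mapsto\langle v,F(gk)\rangle$ with $k\in\mathcal G$, and these lie in $\mathsf{Coef}(\omega)$. Hence every irreducible constituent of $\mathcal V_0$ occurs in $\omega$. So there is an isometry $\iota$ from $\mathcal V_0$ into a multiple of $\omega$ such that
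$$\iota F(g)=(\omega(g)\otimes\mathsf{id})\,\iota F_0.$$

The vectors $F$ and $J_\mu F$ purify $\int\mathsf{proj}(F(g))\,d\mathsf h$ and $\int\mathsf{proj}(F(g))\,d\mu$. Under $\iota$, these are the two states of Definition 1 for $\varphi=\iota F_0$. Uhlmann's theorem gives $V$. ∎

*Proof of Theorem 1.* By dilation, we may assume that the adversary starts in a pure state and applies only unitaries. Write $\beta_i:=\beta_\omega(\mu_i)$ and $J_i:=J_{\mu_i}$.

We split each query into two *steps*. A forward query is $\pi(g_1)$ followed by $\pi(g_2)^{-1}$. An inverse query is $\pi(g_2)$ followed by $\pi(g_1)^{-1}$.

At any moment, the adversary's state is a continuous function $\Psi:\mathcal G^2\to\mathcal W$ of $(g_1,g_2)$. We regard it as a unit vector of $L^2(\mathsf h)\otimes L^2(\mathsf h)\otimes\mathcal W$. It has two properties.

1. Put $\omega_t:=\pi_1\otimes\dots\otimes\pi_t$. After $t_1$ steps involving $g_1$ and $t_2$ steps involving $g_2$,
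$$\Psi\in\mathsf{Coef}(\omega_{t_1})\otimes\mathsf{Coef}(\bar\omega_{t_2})\otimes\mathcal W.$$
2. For all $k\in\mathcal G$, we have $\Psi(kg_1,kg_2)=\lambda(k)\Psi(g_1,g_2)$. Here $\lambda$ is trivial between queries, because then $\Psi$ depends only on $g_2^{-1}g_1$. In the middle of a query, $\lambda$ is $\pi$ acting on the query register.

Consider $F(g_1):=\Psi(g_1,\cdot)\in L^2(\mathsf h)\otimes\mathcal W$. By the second property, $F(kg_1)=\theta(k)F(g_1)$, where $\theta$ is left translation tensored with $\lambda$. So Lemma 1 applies to the first tensor factor of $\Psi$. By symmetry, it also applies to the second. With (P2), we get isometries $V_1,V_2$ satisfying
$$\|V_i\Psi-J_i\Psi\|\le\beta_i\qquad(i=1,2).\tag{1}$$
In (1), the other factor still carries the Haar measure.

An operation that does not involve $g_i$ is a unitary on the remaining tensor factors, so it preserves (1) for the same $V_i$. We therefore choose a new $V_i$ only after steps involving $g_i$. Initially, $\Psi$ is constant and we take $V_i:=J_i$.

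We now track the error
$$e:=\|(J_1\otimes J_2)\Psi-(V_1\otimes V_2)\Psi\|.$$
It is initially $0$, and the adversary's unitaries do not change it.

Consider a step involving $g_1$. It turns $\Psi$ into $\Psi'$, and we replace $V_1$ by $V_1'$. Let $O$ be the unitary on $\mathcal E_{\mu_1}\otimes\mathcal W$ that performs this step on $L^2(\mu_1)\otimes\mathcal W$, by multiplication with $\pi(g_1)^{\pm1}$, and is the identity on the complement. Then $J_1\Psi'=OJ_1\Psi$. The new error $e'$ satisfies
$$\begin{aligned}
e'&\le\|O(J_1\otimes J_2)\Psi-O(V_1\otimes V_2)\Psi\|+\|O(V_1\otimes V_2)\Psi-(V_1'\otimes V_2)\Psi'\|\\
&\overset{(*)}=e+\|OV_1\Psi-V_1'\Psi'\|\\
&\le e+\|OV_1\Psi-OJ_1\Psi\|+\|J_1\Psi'-V_1'\Psi'\|\ \overset{(1)}\le\ e+2\beta_1 .
\end{aligned}$$
Here $(*)$ holds because $O$ is unitary and $V_2$ is an isometry on a factor that the step does not touch.

Likewise, a step involving $g_2$ adds at most $2\beta_2$. At the end, $e\le2q(\beta_1+\beta_2)$.

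The final vector $(J_1\otimes J_2)\Psi$ purifies $\rho_\nu$. The vector $(V_1\otimes V_2)\Psi$ has the same reduced state on $\mathcal W$ as $\Psi$. That state is $\rho_{\mathsf h}$, since $g_2^{-1}g_1$ is Haar distributed under $\mathsf h\times\mathsf h$. Hence $\mathsf B(\rho_\nu,\rho_{\mathsf h})\le e$. ∎

### 5.2 Proof of the rule

**Lemma 2.** *Let $\mathfrak c,\mathfrak d$ be terminating. Let $\delta$ be the largest Bures distance between their outputs on a common pure input.*

*(a) If $\{(1-\varepsilon)\mathsf{EQUAL}\}\,\mathfrak c\sim\mathfrak d\,\{\mathsf{EQUAL}\}$, then $\delta\le2\sqrt\varepsilon$.*

*(b) If $\delta\le\frac12$, then $\{(1-2\delta)\mathsf{EQUAL}\}\,\mathfrak c\sim\mathfrak d\,\{\mathsf{EQUAL}\}$.*

*Proof.* (a) For the input $\psi\otimes\psi$, we get a coupling $\rho$ with $\operatorname{tr}\mathsf{SWAP}\rho\ge1-2\varepsilon$. Let $\Psi$ purify $\rho$. On the left memory, $\Psi$ and $\mathsf{SWAP}\,\Psi$ purify the two outputs. Moreover, $\|\Psi-\mathsf{SWAP}\,\Psi\|^2\le4\varepsilon$.

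(b) Fix $\psi_1,\psi_2$ and put $o:=|\langle\psi_1,\psi_2\rangle|$. Apply a dilation of $\mathfrak d$ to both vectors. Then replace the first result by a purification of the output of $\mathfrak c$ at distance at most $\delta$. This gives purifications $\Psi_1,\Psi_2$ of the two outputs, with a finite-dimensional environment, such that $|\langle\Psi_1,\Psi_2\rangle|\ge o-\delta$.

The difference of their reduced states on the environment is traceless. So it has zero diagonal in some orthonormal basis $(e_k)$. Thus $\Psi_j=\sum_k\sqrt{p_k}\,\phi_{jk}\otimes e_k$, with unit vectors $\phi_{jk}$ and the same weights $p_k$ for $j=1,2$.

The state $\rho:=\sum_kp_k\,\mathsf{proj}(\phi_{1k}\otimes\phi_{2k})$ is a separable coupling of the outputs, and
$$\operatorname{tr}\mathsf{SWAP}\rho=\sum\nolimits_kp_k|\langle\phi_{1k},\phi_{2k}\rangle|^2\ge|\langle\Psi_1,\Psi_2\rangle|^2\ge o^2-2\delta .$$
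Hence $\operatorname{tr}\mathsf{EQUAL}\,\rho\ge\frac{1+o^2}2-\delta\ge(1-2\delta)\frac{1+o^2}2$, as required. ∎

*Proof of Theorem 2.* By the Schmidt decomposition, a reference of the same dimension as $\omega$ suffices in Definition 1. So Lemma 2(a) gives $\beta_\omega(\mu_i)\le2\sqrt{\varepsilon_i}$. By Theorem 1, the outputs of $\mathfrak{adv}(\nu)$ and $\mathfrak{adv}(\mathsf h)$ are within Bures distance $\varepsilon/2$ on every common input. Lemma 2(b) gives the conclusion. ∎

## 6 Example: Feistel networks

**Motivation.** Against the standard oracle $|x\rangle|y\rangle\mapsto|x\rangle|y+g(x)\rangle$, the attack of [KM10] on three rounds is already parallel. But Theorem 1 asks only for parallel security of the *in-place* oracle. We show that three rounds achieve this when the group has few elements of order two.

**Formalizing the networks.** Let $A$ be a finite abelian group of order $N$, and let $A[2]:=\{x:2x=0\}$. For a function $f:A\to A$, an *odd round* and an *even round* are
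$$(L,R)\mapsto(L+f(R),\,R)\qquad\text{and}\qquad(L,R)\mapsto(L,\,R+f(L)).$$
Let $\mu_r$ be the distribution of $r$ alternating rounds with independent uniform round functions, starting with an odd round. Up to a fixed swap of the halves, this is the usual $r$-round network. Here $\mathcal G$ is the symmetric group on $A^2$, and $\pi$ is the in-place oracle.

**Theorem 3.** *Consider an adversary making $q$ adaptive quantum queries to the standard oracles for $g$ and $g^{-1}$, possibly in a superposition of the two directions. The following bounds hold with absolute constants.*

*(a) For five rounds over $A$, its advantage is $O\bigl(q\sqrt{(q^4+|A[2]|\,q^2)/N}\bigr)$. In particular, it is $O(q^3/\sqrt N)$ for $A=\mathbb Z_N$, including $N=2^n$.*

*(b) For seven rounds over $A=\mathbb Z_2^n$, its advantage is $O(q^3/\sqrt N)$.*

With quantum-secure pseudorandom round functions, the five-round network over $\mathbb Z_{2^n}$ is therefore a strong quantum pseudorandom permutation. Theorem 3 follows from a statement about parallel queries.

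**Lemma 3.** *We have $\beta_{\pi^{\otimes q}}(\mu_3)=O\bigl(\sqrt{(q^4+|A[2]|q^2)/N}\bigr)$. For $A=\mathbb Z_2^n$, we have $\beta_{\pi^{\otimes q}}(\mu_4)=O(q^2/\sqrt N)$.*

*Proof of Theorem 3.* Let $g_1,g_2\sim\mu_r$ be independent. In $g_2^{-1}g_1$, the two $r$-th rounds are adjacent and merge into one uniform round. So $g_2^{-1}g_1\sim\mu_{2r-1}$.

A controlled standard query costs two in-place queries: apply $g$, perform the controlled addition, and apply $g^{-1}$. The same holds for $g^{-1}$. So the adversary can be simulated with $4q$ in-place queries in fixed directions. Since $\pi$ is real, Theorem 1 and Lemma 3 apply with $\omega=\pi^{\otimes4q}$. ∎

It remains to prove Lemma 3.

**Warm up.** We first follow a single query through three rounds. Fix a nondegenerate symmetric bicharacter $\chi:A\times A\to\mathrm U(1)$, and put $|\hat v\rangle:=N^{-1/2}\sum_x\overline{\chi(v,x)}\,|x\rangle$. Each round is diagonal in a suitable basis:

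| Round | Label | Basis vector | Eigenvalue |
|---|---|---|---|
| 1 | $a=(v,R)$ | $\lvert\hat v\rangle\lvert R\rangle$ | $\chi(v,f_1(R))$ |
| 2 | $b=(x,u)$ | $\lvert x\rangle\lvert\hat u\rangle$ | $\chi(u,f_2(x))$ |
| 3 | $c=(y,z)$ | $\lvert\hat y\rangle\lvert z\rangle$ | $\chi(y,f_3(z))$ |

We write $|a\rangle,|b\rangle,|c\rangle$ for these basis vectors. Let $(e_b)$ be an orthonormal basis of an auxiliary space. The vectors
$$\kappa_{(w,d)}:=N^{-1}\sum\nolimits_{x,u}\chi(w,x)\chi(u,d)\,e_{(x,u)}\qquad(w,d\in A)$$
form another orthonormal basis. Since $\langle c|b\rangle\langle b|a\rangle=N^{-2}\chi(y-v,x)\chi(u,R-z)$, we have
$$\sum\nolimits_b\langle c|b\rangle\langle b|a\rangle\,e_b=N^{-1}\kappa_{m(a,c)},\qquad m(a,c):=(y-v,\ R-z).\tag{2}$$

So a record of the middle label $b$, read in the basis $\kappa$, is a record of the difference between input and output. For several queries, these differences will determine which input belongs to which output.

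**Databases.** From now on, $a,b,c$ denote tuples of labels, of a common length $s\le q$. We write $a_i=(v_i,R_i)$, $b_i=(x_i,u_i)$ and $c_i=(y_i,z_i)$.

The purification of a uniform round function has an orthonormal basis $|D\rangle$, indexed by functions $D:A\to A$. The vector $|D\rangle$ is the character $f\mapsto\prod_x\chi(D(x),f(x))$. Let $\delta_x$ be the indicator function of $x$. By the table, the three purified rounds record the *databases*
$$D(a):=\sum\nolimits_iv_i\delta_{R_i},\qquad D(b):=\sum\nolimits_iu_i\delta_{x_i},\qquad D(c):=\sum\nolimits_iy_i\delta_{z_i}.$$

Call $b$ *regular* if the $x_i$ are distinct and all $u_i\ne0$. Call $c$ *regular* if the $z_i$ are distinct and all $y_i\neq0$. Two regular tuples have the same database iff one is a reordering of the other.

We consider inputs $\psi=\sum_a|a\rangle\otimes\psi_a$ in $\bigl(\bigoplus_{s\le q}\ell^2(A^2)^{\otimes s}\bigr)\otimes\mathcal R$, where $\mathcal R$ is a reference space. Let $p(\psi)$ be the probability of an irregular outcome when $b$ is measured after the first round.

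**Choosing the inputs.** Let $|+\rangle:=|\hat0\rangle|\hat0\rangle$. Let $\mathcal D_s\subseteq\ell^2(A^2)^{\otimes s}$ consist of the vectors that are supported on tuples of distinct points and are annihilated by $\langle+|$ in each coordinate. This subspace is $\mathcal G$-invariant. Put $\mathcal D:=\bigoplus_{s\le q}\mathcal D_s$.

**Lemma 4.** *Every irreducible constituent of $\pi^{\otimes q}$ occurs in $\mathcal D$. For a unit vector $\psi\in\mathcal D\otimes\mathcal R$, the $x_i$ collide with probability at most $q^2/2N$, and $p(\psi)\le2q^2/N$.*

*Proof.* The orthogonal complement of $\mathcal D_s$ is spanned by images of $\pi^{\otimes(s-1)}$ under equivariant maps, namely duplicating a coordinate and inserting $|+\rangle$. The first claim follows by induction.

A round permutes the computational basis. So the $x_i$ are distributed as if $\psi$ had first been measured in that basis. For distinct points $(L_i,R_i)$ and $(L_j,R_j)$, the values $L_i+f_1(R_i)$ and $L_j+f_1(R_j)$ agree with probability at most $1/N$. This gives the collision bound.

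Now fix $i$. We show that $u_i=0$ has probability at most $1/N$. On the component with $v_i=0$, the round acts trivially on coordinate $i$. There $u_i=0$ is impossible, because $\langle+|$ annihilates that coordinate.

On the other components, fix $v_i\neq0$ and all $a_j$ with $j\ne i$. Different choices remain orthogonal. The databases $D(a)$ for different values of $R_i$ are distinct. Hence projecting onto $u_i=0$ multiplies the squared norm by exactly $1/N$.

Altogether, $p(\psi)\le q^2/2N+q/N\le2q^2/N$. ∎

**Counting ambiguous records.** For tuples $a,c$ and $\sigma\in S_s$, define the tuple $a^\sigma$ by $m(a^\sigma_i,c_i)=m(a_{\sigma(i)},c_{\sigma(i)})$. Explicitly, $a_i^\sigma=(v_i',R_i')$ with
$$v'_i=v_{\sigma(i)}+y_i-y_{\sigma(i)},\qquad R'_i=R_{\sigma(i)}+z_i-z_{\sigma(i)}.$$
Given $c$, these are the inputs that produce the same multiset of differences as $a$.

Call $a$ *$\gamma$-generic* if, for all $i\ne j$, the equation $2R=R_i+R_j$ has at most $\gamma$ solutions $R$. Every tuple is $|A[2]|$-generic. Over $\mathbb Z_2^n$, a tuple with distinct $R_i$ is $0$-generic. Put
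$$\eta:=(q^4+\gamma q^2)/N .$$

**Lemma 5.** *If $a$ is $\gamma$-generic and $\eta\le\frac12$, then for uniform $c$,*
$$\sum\nolimits_{\sigma\ne\mathrm{id}}\Pr\nolimits_c\bigl[D(a^\sigma)=D(a)\bigr]\le2\eta .$$

*Proof.* The indicator of $D(a^\sigma)=D(a)$ is the average of $\prod_i\chi(v_i',f(R_i'))\overline{\chi(v_i,f(R_i))}$ over a uniform function $f:A\to A$. The variable $y_j$ enters only through the factor $\chi\bigl(y_j,f(R'_j)-f(R'_{\sigma^{-1}(j)})\bigr)$. Averaging over $y$ thus gives
$$\Pr\nolimits_c[D(a^\sigma)=D(a)]\le\Pr\nolimits_{f,z}\bigl[\,i\mapsto f(R_i')\text{ is constant on each cycle of }\sigma\,\bigr].$$

On a cycle $C$, the points $R'_i$ are uniform subject to $\sum_CR_i'=\sum_CR_i$. Different cycles are independent. We reveal the nontrivial cycles one at a time, together with the values of $f$ on their points. For a cycle of length $\ell$, we bound the conditional probability that $f$ is constant on it.

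- Let $\ell\ge3$. The first $\ell-1$ points are independent and uniform. Each of the points number $2,\dots,\ell-1$ must either repeat a revealed point or receive a prescribed fresh value. Each time, this has probability at most $q/N$. So we get the bound $p_\ell:=(q/N)^{\ell-2}$.
- Let $\ell=2$. The points are $R$ and $R_i+R_j-R$, with $R$ uniform. Either $R$ was already revealed, or $2R=R_i+R_j$, or $f(R)$ is independent of the other value. So we get the bound $p_2:=(q+\gamma)/N$.

There are at most $q^\ell/\ell$ possible cycles of length $\ell$, and $q^2/N\le\frac12$. The sum in the lemma is therefore at most
$$\exp\Bigl(\sum\nolimits_{\ell\ge2}q^\ell p_\ell/\ell\Bigr)-1\le\exp\Bigl(\frac{q^2(q+\gamma)}{2N}+\frac{2q^4}{3N}\Bigr)-1\le e^{7\eta/6}-1\le2\eta .\qquad∎$$

**Analysis of three rounds.** We use the symmetric product
$$\phi_1\vee\dots\vee\phi_s:=(s!)^{-1/2}\sum\nolimits_{\sigma\in S_s}\phi_{\sigma(1)}\otimes\dots\otimes\phi_{\sigma(s)}.$$
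It is multilinear, and products of different lengths are taken to be orthogonal. For vectors from one orthonormal basis, the inner product of two symmetric products is the number of permutations that turn one tuple into the other.

**Lemma 6.** *Let $\psi$ be a unit vector such that every $a$ with $\psi_a\neq0$ is $\gamma$-generic. Then the output of three rounds on $\psi$ is within Bures distance $2\sqrt{p(\psi)}+7\sqrt\eta$ of a $\mathcal G$-invariant positive operator.*

*Proof.* We may assume $\eta\le\frac12$, since otherwise the zero operator will do. Write $p:=p(\psi)$. Let $\mathsf{red}$ denote the reduced operator on the query registers and $\mathcal R$. The output is $\mathsf{red}\,\Theta$, where
$$\Theta:=\sum\nolimits_{a,b,c}\langle c|b\rangle\langle b|a\rangle\ |c\rangle\otimes\psi_a\otimes|D(a)\rangle|D(b)\rangle|D(c)\rangle .$$

*Step 1: replacing the middle database.* Define $\Theta'$ like $\Theta$, with $e_{b_1}\vee\dots\vee e_{b_s}$ in place of $|D(b)\rangle$. By (2) and multilinearity,
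$$\Theta'=\sum\nolimits_{a,c}N^{-s}\,|c\rangle\otimes\psi_a\otimes E(a,c),$$
where
$$E(a,c):=|D(a)\rangle\otimes\bigl(\kappa_{m(a_1,c_1)}\vee\dots\vee\kappa_{m(a_s,c_s)}\bigr)\otimes|D(c)\rangle .$$

For tuples $a,a',c$ of the same length,
$$\langle E(a',c),E(a,c)\rangle=[D(a')=D(a)]\cdot\#\{\sigma:a'=a^\sigma\}.\tag{3}$$
Averaged over $c$, this is a symmetric nonnegative matrix in $(a,a')$. By Lemma 5, its rows with $\psi_a\ne0$ sum to at most $1+2\eta$. Using $|\langle\psi_{a'},\psi_a\rangle|\le\frac12(\|\psi_a\|^2+\|\psi_{a'}\|^2)$, we obtain
$$\|\Theta'\|^2\le1+2\eta.$$

In both $\Theta$ and $\Theta'$, the terms with different $b$ are orthogonal, because $|b\rangle\mapsto\sum_c\langle c|b\rangle|c\rangle|D(c)\rangle$ is an isometry. On regular tuples, the vectors $|D(b)\rangle$ and $e_{b_1}\vee\dots\vee e_{b_s}$ have the same Gram matrix. So the parts of $\Theta$ and $\Theta'$ with regular $b$ have the same reduced operator, and both have squared norm $1-p$. The remaining parts have squared norms $p$ and at most $p+2\eta$. Hence
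$$\mathsf B(\mathsf{red}\,\Theta,\mathsf{red}\,\Theta')\le\sqrt p+\sqrt{p+2\eta}.\tag{4}$$

*Step 2: an invariant state.* Let $e_{a_i,c_i}$ be orthonormal vectors indexed by pairs of labels, and define
$$\Omega:=\sum\nolimits_{a,c}N^{-s}\,|c\rangle\otimes\psi_a\otimes P(a,c),\qquad P(a,c):=e_{a_1,c_1}\vee\dots\vee e_{a_s,c_s}.$$

Each query register is maximally entangled with one of the indices $c_i$ of $P$. So applying a unitary $U$ to all query registers has the same effect as applying $U^{\mathsf T}$ to all these indices. Thus $\mathsf{red}\,\Omega$ is invariant under all such $U$, and in particular under $\mathcal G$.

The row sums of the corresponding matrix are $\mathbb E_c\,\#\{\sigma:c\circ\sigma=c\}=\prod_{j<s}(1+j/N^2)$. As in Step 1, this gives $\|\Omega\|^2\le1+\eta$.

*Step 3: comparing the two.* Call $(a,c)$ *good* if $c$ is regular and $D(a^\sigma)\ne D(a)$ for all $\sigma\neq\mathrm{id}$. A uniform $c$ is irregular with probability at most $2q^2/N\le2\eta$. By Lemma 5, for each $a$ with $\psi_a\ne0$, the pair $(a,c)$ is therefore good with probability at least $1-4\eta$.

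Let $(a,c)$ be good. By (3), $|c\rangle\otimes E(a,c)$ is a unit vector, orthogonal to the corresponding vector of every other pair, good or not. The same holds for $|c\rangle\otimes P(a,c)$, since the entries of $c$ are distinct. So the good parts of $\Theta'$ and $\Omega$ have squared norm at least $1-4\eta$ and are orthogonal to the remaining parts. Those have squared norms at most $6\eta$ and $5\eta$, respectively.

Now let $(a,c)$ and $(a',c')$ both be good, and suppose $\langle E(a',c'),E(a,c)\rangle\ne0$. Then $D(c')=D(c)$, so $c'$ is a reordering of $c$. The vector $E$ does not change under simultaneous reordering of its arguments. By (3), $a'$ is therefore the same reordering of $a$, and the inner product is $1$.

Thus, on good pairs, the Gram matrix of $E$ is $1$ for simultaneous reorderings and $0$ otherwise. This is also the Gram matrix of $P$. So the good parts of $\Theta'$ and $\Omega$ have the same reduced operator, and
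$$\mathsf B(\mathsf{red}\,\Theta',\mathsf{red}\,\Omega)\le\sqrt{6\eta}+\sqrt{5\eta}.$$
Together with (4), this proves the lemma. ∎

*Proof of Lemma 3.* By (P3) and Lemma 4, it suffices to consider unit inputs $\psi\in\mathcal D\otimes\mathcal R$.

It also suffices to show that the output is within a distance $\delta$ of some invariant operator $\tau$. Indeed, the Haar twirl fixes $\tau$ and maps the real output to the ideal output. So the ideal output is also within $\delta$ of $\tau$, and the two outputs are within $2\delta$ of each other.

For three rounds, apply Lemma 6 with $\gamma=|A[2]|$. Lemma 4 gives $p(\psi)\le2q^2/N$.

For four rounds over $\mathbb Z_2^n$, we may assume $q^2\le N$. Run the first round and add its purification to the reference. The resulting vector $\psi'$ still lies in $\mathcal D$ tensored with the enlarged reference. We analyze the remaining three rounds with the two halves interchanged.

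By Lemma 4, the values read by the next round collide with probability at most $q^2/2N$. Let $\psi''$ be the normalized projection of $\psi'$ onto distinct values. Then $\|\psi'-\psi''\|\le q/\sqrt N$. Applying Lemma 4 to $\psi'$, we get
$$\sqrt{p(\psi'')}\le\sqrt{p(\psi')}+q/\sqrt N=O(q/\sqrt N).$$
Lemma 6 applies to $\psi''$ with $\gamma=0$. Hence $\delta=O(q^2/\sqrt N)$. ∎

## A Comparison with the classical theorem

- **No bad event.** The classical argument shows that every transcript has at least $1-\delta$ times its ideal probability, for a small $\delta$ (see [CPS14]). The quantum analogue fails for one query.

  Let $\mathcal G=\{\pm1\}^n$ and $\pi(g)=\operatorname{diag}(1,s_1,\dots,s_n)$ for $g=(s_1,\dots,s_n)$. Under $\mu$, let the signs be independent with mean $\varepsilon$. The channel $\Phi_\mu^\pi$ has environment vectors $e_0$ and $\varepsilon e_0+\sqrt{1-\varepsilon^2}\,e_i$, so $\beta_\pi(\mu)\le\sqrt2\,\varepsilon$. Under the composition $\nu$ of two samples, the signs have mean $\varepsilon^2$.

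  Some one-query adversary accepts with amplitude proportional to $F:=1-\sum_is_i/(n\varepsilon^2)$. We have $\mathbb E_{\mathsf h}|F|^2\ge1$, but $\mathbb E_\nu|F|^2\le1/(n\varepsilon^4)$. So the ratio of real to ideal acceptance probability tends to $0$ as $n\to\infty$.

- **The loss.** The classical bound is the sum of the two non-adaptive advantages [MPR07]. Ours has a factor $q$ and, in terms of diamond distance, a square root. We do not know whether either is necessary.

- **Statistical hypotheses.** Both theorems assume security against computationally unbounded adversaries. The computational version of the classical theorem fails under the decisional Diffie–Hellman assumption [Pie05]. In applications, pseudorandom components are first replaced by random ones.

- **The number of rounds.** Classically, four Feistel rounds suffice for queries in both directions [LR88]. For quantum queries, we leave open whether four rounds suffice over $\mathbb Z_N$, and whether five or six suffice over $\mathbb Z_2^n$.
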